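\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Ome}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\begin{document}
\title{Symmetry of $f$-extremal annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the shape of the topological annuli $\Ome\subset\s^2$ that carry a positive solution of $\Delta u+f(u)=0$ with $u=0$ and $|\nabla u|$ constant on $\partial\Ome$, for every concave $C^1$ function $f$ with $f(0)\ge0$. Such an annulus contains a great circle and is symmetric about it. Moreover, it is either a rotational band or a domain of Delaunay type: it consists of $N\ge2$ congruent bulges, it has the symmetry group of a regular prism, and its width decreases from each bulge to the next neck. In the second case the solution is determined by $N$, its Neumann constant and its maximum.

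No symmetry and no condition on the critical points of $u$ is assumed. The result covers the Allen--Cahn equation and all annuli that are extremal for the first Dirichlet eigenvalue, whatever the eigenvalue. It is a counterpart, for overdetermined problems, of the theorems of Brendle and Andrews--Li on embedded tori in $\s^3$.
\end{abstract}

\noindent{\bf MSC 2020:} 35N25; 35B06; 58J50.\\
{\bf Key Words:} Overdetermined problems; Extremal domains; Nodal sets; Reflection method.

\section{Introduction}

A domain $\Ome$ of the unit sphere $\s^2$ is \emph{$f$-extremal} if, for some constant $\alpha>0$, one can solve the overdetermined elliptic problem (OEP)
\begin{equation}\label{eq:oep}
\begin{cases}
\Delta u+f(u)=0&\text{in }\Ome,\\
u>0&\text{in }\Ome,\\
u=0,\quad|\nabla u|=\alpha&\text{on }\partial\Ome.
\end{cases}
\end{equation}
For $f(x)=\lambda x$, these are the critical points of the first Dirichlet eigenvalue among domains of given area.

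Bounded $f$-extremal domains of $\R^n$ are balls, by the moving plane argument of Serrin \cite{Se}. The same argument works inside a hemisphere \cite{KP}. In the whole sphere there is no position from which to start moving a plane, and the answer depends on the topology of $\Ome$. For disks, the question is the spherical form of a conjecture of Berestycki, Caffarelli and Nirenberg \cite{BCN}. Espinar and Mazet, building on a method of G\'alvez and Mira \cite{GM}, obtained the following answer.

\begin{quote}
\textbf{Theorem \cite{EM}.} \textit{Let $f$ be $C^1$, with $f(x)>0$ and $f(x)\ge xf'(x)$ for $x>0$. Then the only $f$-extremal topological disks of $\s^2$ are geodesic disks.}
\end{quote}

Some hypothesis on $f$ is necessary \cite{RSW}. In the analogy between OEPs and constant mean curvature (CMC) surfaces, this theorem corresponds to Hopf's uniqueness of CMC spheres. The next topological type corresponds to the Lawson and Pinkall--Sterling conjectures, proved by Brendle \cite{Br} and by Andrews and Li \cite{AL}: an embedded CMC torus of $\s^3$ is a tube around a great circle, or a Delaunay surface with several equal bulges along it. So one is led to ask:

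\begin{quote}
\textbf{Question.} \textit{Is every $f$-extremal annulus of $\s^2$ either a band around a great circle, or a symmetric chain of equal bulges along it?}
\end{quote}

The second alternative cannot be dropped. For $f\equiv1$, Fall, Minlend and Weth \cite{FMW} obtained such chains by bifurcation from the bands. In the direction of rigidity, Espinar and Mar\'in \cite{EMa1,EMa2} proved rotational symmetry for several nonlinearities, assuming that $u$ has infinitely many maximum points. Recently Parise and Zhu, in their proof of the critical catenoid conjecture, removed this assumption for one nonlinearity (see also Souam \cite{So}).

\begin{quote}
\textbf{Theorem \cite{PZ}.} \textit{If $f(x)=2x$, every $f$-extremal annulus of $\s^2$ is a rotational band.}
\end{quote}

Their proof goes through a free boundary minimal surface, which is attached to $u$ only for the eigenvalue $2$. Likewise, the description of planar Serrin rings by Cerezo, Fern\'andez and Mira \cite{CFM} concerns the torsion equation, where methods of integrable systems are available. No such structure is known for a general eigenvalue, or for nonlinear $f$.

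We answer the Question affirmatively under the hypothesis
\begin{equation}\label{eq:hypo}\tag{$H_c$}
f\text{ is concave and $C^1$ on $[0,\infty)$, and }f(0)\ge0.
\end{equation}
This class contains all the examples treated in \cite{EM}. The precise statement is Theorem~\ref{th:A}. Theorem~\ref{th:B} adds that a chain with $N$ bulges is determined by $\alpha$ and $\max u$. We do not decide for which $(f,\alpha)$ such chains exist.

The main difficulty is to find the first symmetry. At each point $x\in\Ome$, exactly one radial solution is tangent to $u$; let $C(x)$ be its center. We consider the points $x$ where $u$ is tangent to a mirror image of itself and the mirror separates $x$ from $C(x)$. Such \emph{crossed contacts} exist near a maximum of $u$. Unless the mirror is a symmetry, a contact is a saddle, so it survives when the reflected copy is raised through a family of solutions. We show that it can neither escape through the boundary nor stop being crossed. But no contact is left once the copy is high enough, so the mirror was a symmetry. The remaining symmetries come from a convexity property of the sublevel sets of $u$.

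We use several known ideas. The tangent radial solutions are those of \cite{EM}. Proposition~\ref{prop:grad} is a gradient estimate in the tradition of Weinberger \cite{We}; compare \cite{EMa2}, where reflections in the universal cover of a twice punctured sphere also appear. Proposition~\ref{prop:two} is a two-piece property in the spirit of Ros \cite{Ro}. Claim~\ref{cl:convex} adapts the envelope method of Colesanti and Salani \cite{CS,CuS}, and Claim~\ref{cl:equator} is a localized Alexandrov reflection, as in \cite{KKS}.

Section~\ref{sec:cand} introduces the solutions with which $u$ will be compared. Section~\ref{sec:holes} studies how a radial solution meets $u$ and the complement of $\Ome$. Section~\ref{sec:main} contains the main theorems, their applications and their proofs.

\section{Candidate solutions}\label{sec:cand}

Throughout, $f$ satisfies \eqref{eq:hypo} and $\Ome=\s^2\setminus(\overline D_1\cup\overline D_2)$, where the \emph{holes} $D_1,D_2$ are topological disks with $C^2$ boundaries and disjoint closures. The function $u\in C^2(\overline\Ome)$ solves \eqref{eq:oep} and is extended by $0$ to the holes. We write $\nu$ for the inner unit normal of $\Ome$, and $\kappa$ for the curvature of $\partial\Ome$ with respect to $\nu$. With this convention a geodesic disk of radius $r$ has $\kappa=\cot r$. A \emph{solution} is a solution of $\Delta w+f(w)=0$, and a \emph{symmetry} is an isometry $g$ of $\s^2$ with $u\circ g=u$.

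Let $M=\max u$. The strong maximum principle gives $f(M)>0$, so $f>0$ on $(0,M]$. We are free to change $f$ on $(M,\infty)$, so we may assume that one of the following holds.
\begin{itemize}
\item \emph{Linear case:} $f(x)=\lambda x$ for all $x\ge0$, with $\lambda>0$. We set $b=\infty$.
\item \emph{Nonlinear case:} $f$ is not of this form on $[0,M]$, and $f(b)=0$ for some $b>M$.
\end{itemize}

\subsection{Comparison and contacts}

By \eqref{eq:hypo}, $f(cx)\le cf(x)$ for $c\ge1$ and $x\ge0$. This gives a comparison principle.

\begin{lemma}\label{lem:comp}
Let $G\ne\s^2$ be open and let $w_1,w_2\in C(\overline G)$, with $w_2>0$ on $\overline G$ and $w_1\le w_2$ on $\partial G$. If $w_2$ is a solution in $G$ and $w_1$ is a subsolution in $\{w_1>w_2\}$, then $w_1\le w_2$ in $G$.
\end{lemma}

\begin{proof}
Otherwise $c=\max w_1/w_2>1$, and $cw_2$ is a supersolution. The set $\{w_1=cw_2\}$ is a nonempty compact subset of $G$. It is also open, by the strong maximum principle. This is impossible.
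\end{proof}

The difference $w$ of two solutions satisfies $\Delta w+Vw=0$ with $V$ bounded. We say that the solutions are \emph{tangent} at $x$, or that $x$ is a \emph{critical zero} of $w$, if $w(x)=0$ and $\nabla w(x)=0$. We recall the theorem of Hartman and Wintner \cite{HW}. Near a zero, either $w\equiv0$ or, in a conformal coordinate,
$$
w=P+o(|z|^j),\qquad\nabla w=\nabla P+o(|z|^{j-1}),
$$
where $P\neq0$ is a homogeneous harmonic polynomial of degree $j\ge1$. In the second case the nodal set divides a small disk into $2j$ \emph{sectors} of alternating signs, and $w$ has only simple zeros on the boundary circle. At a critical zero, $j\ge2$.

We will often use unique continuation in the following form. Consider two positive solutions on two domains, vanishing on the respective boundaries. If they agree on an open set, or have the same Cauchy data on a common boundary arc, then the domains and the solutions coincide. Indeed, they agree on a component of the intersection of the domains, and so both vanish on the boundary of that component.

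The next lemma says that tangencies persist.

\begin{lemma}\label{lem:pers}
Let $w_{h,t}$ be functions defined near $x_0$, for small $|h|$ and small $t\ge0$, depending continuously on $(h,t)$ in the $C^1$ topology. Assume that
\begin{itemize}
\item $w=w_{0,0}$ is a difference of two solutions, with a critical zero at $x_0$, and $w\not\equiv0$ near $x_0$;
\item $w_{h,0}-w$ has the sign of $h$ in a fixed neighborhood of $x_0$.
\end{itemize}
Then, for every small $t>0$, some $w_{h,t}$ has a critical zero $x$, with $(h,x)\to(0,x_0)$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $K$ be an arbitrarily small closed disk centered at $x_0$. Choose $p_1,q_1,p_2,q_2\in\partial K$ in four consecutive sectors, with $w(p_i)>0>w(q_i)$. Take $\eps>0$ arbitrarily small. For $|h|\le\eps$ and $t$ small, $w_{h,t}$ has the same signs as $w$ at these points, and its zeros on $\partial K$ are simple.

A path through $x_0$ joins $p_1$ to $p_2$ in $K\cap\{w_{\eps,0}>0\}$. Another one joins $q_1$ to $q_2$ in $K\cap\{w_{-\eps,0}<0\}$. Both paths keep their signs for small $t$. So the property that $p_1,p_2$ lie in the same component of $K\cap\{w_{h,t}>0\}$ holds for $h=\eps$ and fails for $h=-\eps$.

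This property is open in $h$, and the corresponding property for $K\cap\{w_{h,t}\ge0\}$ is closed in $h$. The two are equivalent when $w_{h,t}$ has no critical zero in $K$. Hence there is a critical zero for some $h\in[-\eps,\eps]$.
\end{proof}

\subsection{The tangent candidate}

For $0<\tau<b$, let $U_\tau$ solve
$$
U''+(\cot\rho)U'+f(U)=0,\qquad U(0)=\tau,\quad U'(0)=0.
$$

\begin{proposition}\label{prop:cand}
The function $U_\tau$ has a first zero $r_\tau\in(0,\pi)$, and $U_\tau'<0$ on $(0,r_\tau]$. Both $r_\tau$ and the positive values $U_\tau(\rho)$, $\rho<r_\tau$, are nondecreasing in $\tau$. The map
$$
(\tau,\rho)\mapsto\big(U_\tau(\rho),|U_\tau'(\rho)|\big),\qquad 0<\tau<b,\quad 0\le\rho\le r_\tau,
$$
is a homeomorphism onto $[0,b)\times[0,\infty)\setminus\{(0,0)\}$. At a fixed level, the slope is strictly increasing in $\tau$.
\end{proposition}

\begin{proof}
This is proved in \cite[Section 3.2]{EM}, with $b=\infty$, when $f>0$ and $f\ge xf'$ on $(0,\infty)$. That covers the linear case. In the nonlinear case, $f$ agrees with such a function on $[0,b']$, for each $b'<b$. So we only have to check that the slope at a fixed level $\ell<b$ tends to $\infty$ as $\tau\to b$.

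Now $U_\tau\to b$ locally uniformly in $[0,\pi)$. Hence $U_\tau$ falls from $(\ell+b)/2$ to $\ell$ on an interval shrinking to $\pi$. By the equation, $U_\tau$ is concave on that interval, and the assertion follows.
\end{proof}

The \emph{candidate} of center $C$ and height $\tau$ is the function $U_\tau(\dist(\cdot,C))$ on the geodesic disk $B(C,r_\tau)$. Let $w$ be a solution with values in $[0,b)$, and let $x$ be a point where $(w,\nabla w)\ne0$. By Proposition~\ref{prop:cand}, exactly one candidate is tangent to $w$ at $x$. We denote its height by $\tau_w(x)\ge w(x)$.

For $w=u$, we call this candidate $v_x$ and its center $C(x)$. With $\rho=\dist(x,C(x))$ we have, in $\R^3$,
\begin{equation}\label{eq:center}
C(x)=(\cos\rho)\,x+\frac{\sin\rho}{|\nabla u|}\nabla u(x).
\end{equation}
The maps $\tau_u$ and $C$ are continuous on $\overline\Ome$, and $C(x)=x$ exactly at the critical points of $u$. As $x$ tends to a critical point $x_0$, we have $|\nabla u|/\rho\to f(u(x_0))/2$. Since $\Ome$ is not a disk, $u$ does not agree with a candidate on any open subset of $\Ome$.

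The boundary conditions say that $\tau_u$ equals a constant $\tau_0$ on $\partial\Ome$. We put
$$
U=U_{\tau_0},\qquad R=r_{\tau_0},\qquad\text{so that }|U'(R)|=\alpha.
$$

\begin{proposition}\label{prop:grad}
We have $\tau_u<\tau_0$ in $\Ome$. Consequently $M<\tau_0$, the function $d=U^{-1}\circ u$ satisfies $|\nabla d|\le1$, and $\kappa\le\cot R$ on $\partial\Ome$.
\end{proposition}

\begin{proof}
Suppose that $\tau_u$ attains its maximum $\tau$ over $\overline\Ome$ at $x_0\in\Ome$. If $\nabla u(x_0)\ne0$, let $C_h$ be obtained by moving $C(x_0)$ a signed distance $h$ away from $x_0$. Lemma~\ref{lem:pers}, applied to $u-U_{\tau+t}(\dist(\cdot,C_h))$, gives points where $\tau_u=\tau+t$. This is a contradiction.

If $\nabla u(x_0)=0$, then $u(x_0)=\tau$. The inequality $\tau_u\le\tau$ says that $U_\tau^{-1}\circ u$ has gradient of length at most $1$ where it is positive. So $U_\tau^{-1}\circ u\le\dist(\cdot,x_0)$ near $x_0$, that is, $u\ge v_{x_0}$. The strong maximum principle gives $u=v_{x_0}$ near $x_0$, again a contradiction.

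Thus $\tau_u<\tau_0$ in $\Ome$, and $|\nabla d|\le1$. For $x\in\partial\Ome$ and small $r>0$ we get $u(\exp_x(r\nu))\le U(R-r)$. The two sides agree to first order at $r=0$. Their second derivatives there are $\alpha\kappa-f(0)$ and $\alpha\cot R-f(0)$.
\end{proof}

\subsection{A family of solutions above $u$}

\begin{proposition}\label{prop:family}
There are solutions $u_t:\overline\Ome\to[0,b)$, $0\le t<b$, with the following properties.
\begin{itemize}
\item[$(i)$] $u_0=u$, the map $t\mapsto u_t$ is continuous in $C^1(\overline\Ome)$, and $u_t(x)$ is strictly increasing in $t$ for $x\in\Ome$.
\item[$(ii)$] $u_t$ equals a constant $\beta_t$ on $\partial\Ome$, and $u_t>\beta_t$ in $\Ome$.
\item[$(iii)$] If $t>0$, then $\tau_{u_t}>\tau_0$ on $\partial\Ome$.
\item[$(iv)$] If $t$ is close enough to $b$, then $\tau_{u_t}>\tau_0$ on $\overline\Ome$.
\end{itemize}
\end{proposition}

\begin{proof}
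In the linear case take $u_t=(1+t)u$, so that $\tau_{u_t}=(1+t)\tau_u$.

In the nonlinear case, let $u_t$, for $t>0$, be the positive solution equal to $t$ on $\partial\Ome$. It exists because the constants $t$ and $b$ are a subsolution and a supersolution. By Lemma~\ref{lem:comp} and the strong maximum principle, it is unique, strictly increasing in $t$, and $\max(u,t)<u_t<b$ in $\Ome$. This gives $(ii)$ and $(iv)$. Elliptic estimates and uniqueness give the continuity at every $t>0$.

As $t\to0$, $u_t$ converges in $C^1$ to a solution $\hat u\ge u$ vanishing on $\partial\Ome$. As in \cite{BO}, Green's formula gives
$$
\int_\Ome u\hat u\Big(\frac{f(u)}u-\frac{f(\hat u)}{\hat u}\Big)=0,
$$
and the integrand is nonnegative. If $\hat u\ne u$, then $\hat u>u$ in $\Ome$, so $f(x)/x$ is constant on some interval $[M,M+\eps]$. By \eqref{eq:hypo} it is then constant on $(0,M]$, which we have excluded. So $(i)$ holds.

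We prove $(iii)$. As $\tau$ goes from $\tau_0$ to $b$, the value $U_\tau(R)$ goes from $0$ to $b$. Choose $\tau>\tau_0$ so that $W=U_\tau$ satisfies $W(R)=t$. Define $\psi$ on $[0,\tau_0)$ by $W=\psi\circ U$. The function $J=(\sin\rho)\big(f(U)W'-f(W)U'\big)$ vanishes at $0$. On $(0,R]$ we have
$$
J'=(\sin\rho)\,U'W'\big(f'(U)-f'(W)\big)\ge0,\qquad
\Big(\frac{W'}{U'}\Big)'=\frac{J}{U'^2\sin\rho}\ge0,
$$
because $W\ge U$ and $f$ is concave. Since $\psi'\circ U=W'/U'$ and $U$ decreases, $\psi''\le0$.

The equations of $U$ and $W$ give $\psi''(U)U'^2-\psi'(U)f(U)+f(\psi(U))=0$. Therefore, by Proposition~\ref{prop:grad},
$$
\Delta\psi(u)+f(\psi(u))=\psi''(u)\,U'(d)^2\big(|\nabla d|^2-1\big)\ge0.
$$
Lemma~\ref{lem:comp} gives $\psi(u)\le u_t$, with equality on $\partial\Ome$. So on $\partial\Ome$ we have $u_t=W(R)$ and $|\nabla u_t|\ge\psi'(0)\alpha=|W'(R)|$. This means that $\tau_{u_t}\ge\tau>\tau_0$.
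\end{proof}

We extend $u_t$ to the holes by the constant $\beta_t$. Unique continuation, used at the level $\beta_t$, shows that $u_t$ does not agree with a candidate on any open subset of $\Ome$.

\section{The holes and the two-piece property}\label{sec:holes}

\subsection{Nodal domains do not disappear}

All our reflection arguments rest on the following form of the maximum principle.

\begin{lemma}\label{lem:cont}
Let $\tilde u$ solve \eqref{eq:oep} on an annulus, with the same $\alpha$ as $u$. Let $g_k\to g$ be isometries of $\s^2$ with $\tilde u\circ g\not\equiv u$, and let $G_k$ be a component of $\{\tilde u\circ g_k>u\}$. Then, along a subsequence, there are points $p_k\in G_k$ converging to a point where $\tilde u\circ g>u$.
\end{lemma}

\begin{proof}
Put $w_k=\tilde u\circ g_k-u$ and $w=\tilde u\circ g-u$. Let $\Ome_k$ and $\Ome_\infty$ be the domains of $\tilde u\circ g_k$ and $\tilde u\circ g$. We may assume that $\overline G_k$ converges, in the Hausdorff sense, to a connected compact set $K\subset\overline\Ome_\infty$. Suppose that $w=0$ on $K$, and let $p\in K$.

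Assume that $p\in\Ome$. Then $p\in\Ome_\infty$, and $w$ has only simple zeros on a small circle around $p$. By Lemma~\ref{lem:comp}, $G_k$ is not enclosed by this circle. So, for large $k$, it contains a maximal arc of the circle on which $w_k>0$. These arcs subconverge to an arc on which $w>0$, a contradiction. Hence $K\subset\partial\Ome_\infty\setminus\Ome$.

Assume next that $p\notin\partial\Ome$, or that the inner normals of $\Ome$ and $\Ome_\infty$ at $p$ differ. Choose a rotation field that, at $p$, points into $\Ome_\infty$ and, if $p\in\partial\Ome$, out of $\Ome$. Near $p$, $w_k$ is nondecreasing along its orbits. So $G_k$ contains forward orbits of a fixed length, starting at points that tend to $p$. The limit orbit contains points where $w>0$, again a contradiction.

Thus $K\subset\partial\Ome\cap\partial\Ome_\infty$, and the Cauchy data agree on $K$. By unique continuation $K$ contains no arc, so $K=\{p\}$. Let $\Phi_h$ be a rotation flow with velocity $\nu$ at $p$. Near $p$, $u$ is nondecreasing along the flow, and strictly increasing inside $\Ome$. For large $k$ there is a least $h=h_k>0$ such that
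$$
u\circ\Phi_h\ge\tilde u\circ g_k\quad\text{on }G_k,
$$
and $h_k\to0$. Equality holds at some $q\in\overline G_k$.

If the common value at $q$ is positive, then $u(q)<u(\Phi_hq)$. So $q\in G_k$, and the strong maximum principle applies at $q$. If the common value is zero, then $q\in\partial\Ome_k$ and $\Phi_hq\in\partial\Ome$, so $q\notin\overline\Ome$. Then $G_k$ coincides with $\Ome_k$ near $q$. Both functions have slope $\alpha$ at $q$, and Hopf's lemma applies. In both cases $u\circ\Phi_{h_k}\equiv\tilde u\circ g_k$. In the limit $u\equiv\tilde u\circ g$, contrary to the assumption.
\end{proof}

When $\tilde u=u$ and the $g_k$ are reflections, the lemma also holds with the inequalities reversed, since $g_k$ exchanges $\{u\circ g_k>u\}$ and $\{u\circ g_k<u\}$.

\subsection{The geometry of the holes}

\begin{lemma}\label{lem:double}
Let $D$ be a hole. No geodesic segment of length less than $\pi$ has its endpoints on $\partial D$, its interior outside $\overline D$, and is orthogonal to $\partial D$ at both ends.
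\end{lemma}

\begin{proof}
Suppose that $[x,y]$ is such a segment. It cuts $\s^2\setminus\overline D$ into two disks. Since $-x\notin[x,y]$, the closure of one of them, say $P$, does not contain $-x$. We now turn the segment slightly about $y$, so that the interior angle of $P$ at $y$ becomes obtuse. We then extend it slightly beyond its other end, up to a point $a\in D$. After these small changes, $\pm a\notin\overline P$.

Consider the universal cover of $\s^2\setminus\{\pm a\}$, with polar coordinates $(r,\vartheta)\in(0,\pi)\times\R$. Pull back $u$, and let $\widehat\Ome=\{u>0\}$ in the cover. Lift $\overline P$ to a compact disk, so that the segment lies in $\{\vartheta=0\}$ and $P$ is adjacent to it on the side $\vartheta>0$. For $\mu\ge0$, let $\sigma_\mu(r,\vartheta)=(r,2\mu-\vartheta)$. This map covers a reflection of $\s^2$, denoted in the same way. Consider the inequality
\begin{equation}\label{eq:mp}
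u\le u\circ\sigma_\mu\quad\text{on }P_\mu=P\cap\{\vartheta>\mu\}.
\end{equation}
It is void for large $\mu$. It fails for $\mu=0$, because the obtuse angle makes $\sigma_0$ send some points of $P\cap\widehat\Ome$ near $y$ into $D$. So there is a least $\mu_*>0$ such that \eqref{eq:mp} holds for all $\mu\ge\mu_*$.

On $\partial P_\mu$ we have $u=0$ or $\vartheta=\mu$. Hence, whenever \eqref{eq:mp} fails, $P_\mu$ contains a lift of a whole component of $\{u>u\circ\sigma_\mu\}\subset\s^2$. This happens along a sequence $\mu_k\uparrow\mu_*$. Since \eqref{eq:mp} holds at $\mu_*$, Lemma~\ref{lem:cont} shows that $\sigma_{\mu_*}$ is a symmetry.

The mirror of a symmetry is never tangent to $\partial\Ome$. So $\mu_*<\max_{\overline P}\vartheta$, and $\widehat\Ome\cap P_{\mu_*}$ is nonempty. Let $A$ be one of its components. By \eqref{eq:mp}, $u_\vartheta\le0$ in $A$. So one can move from any point of $A$ to the mirror by decreasing $\vartheta$, without leaving $\widehat\Ome$.

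It follows that $A$, its mirror image and their common boundary in $\widehat\Ome$ form a component of $\widehat\Ome$, which retracts onto an interval. This component is bounded in $\vartheta$, so no nontrivial deck transformation preserves it. It is therefore homeomorphic to $\Ome\setminus\{\pm a\}$. But this set is not simply connected.
\end{proof}

\begin{proposition}\label{prop:reach}
Let $D$ be a hole. For $x\in\partial D$ and $0<r<R$, the point $x$ is the unique point of $\overline D$ nearest to $E(x,r)=\exp_x(r\nu)$. Moreover, if $B$ is an open geodesic disk of radius at most $R$, then $\overline D\cap B$ is empty or connected.
\end{proposition}

\begin{proof}
The Jacobian of $E$ is $\cos r-\kappa\sin r$. It is positive for $r<R$, by Proposition~\ref{prop:grad}. Let $r$ now be the distance from $\overline D$ to its cut locus, and suppose that $r<R$. A nearest cut point $m$ is not focal, so $m=E(x,r)=E(y,r)$ with $x\ne y$. The two segments arrive at $m$ from opposite directions. Otherwise, as in Klingenberg's lemma \cite{Kl}, we could shorten both while keeping their lengths equal, and find a nearer cut point.

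Lemma~\ref{lem:double} now gives $r\ge\pi/2$. The regular closed curve $E(\cdot,r)$ stays at distance at least $r$ from $\overline D$, and in particular from $x$ and $y$. If $r>\pi/2$, the only point at distance at least $r$ from both $x$ and $y$ is $m$, which is absurd. If $r=\pi/2$, the curve covers the great circle with poles $x,y$. Then $\overline D\subset\{x,y\}$, which is also absurd. This proves the first statement.

Let $m$ be the center of $B$. Each component of $\overline D\cap B$ contains a local minimum point of $\dist(m,\cdot)$ on $\overline D$. Such a point is either $m$, or a point $x\in\partial D$ with $m=E(x,r)$ and $0<r<R$. In both cases it is the unique point of $\overline D$ nearest to $m$.
\end{proof}

\subsection{The two-piece property}

\begin{proposition}\label{prop:two}
Let $v$ be a candidate of height less than $\tau_0$, defined on the disk $B$. Assume that $v$ is tangent to $u_t$ at $y\in\Ome$, for some $t\ge0$. Then:
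\begin{itemize}
\item[$(i)$] The set $\boN=\{p\in B\,|\,u_t(p)<v(p)\}$ has two components. One meets $\overline D_1$ and not $\overline D_2$, and the other meets $\overline D_2$ and not $\overline D_1$.
\item[$(ii)$] The difference $u_t-v$ vanishes to order exactly $2$ at $y$, and $\boN\cup\{y\}$ is connected.
\item[$(iii)$] No other point of $\Ome$ is a point of tangency of $v$ and $u_t$.
\item[$(iv)$] If $t>0$, then $v$ is not tangent to $u$ at any point of $\Ome$.
\end{itemize}
\end{proposition}

\begin{proof}
We first show that each component $G$ of $\boN$ meets a closed hole. Suppose that $G\subset\Ome$. By Lemma~\ref{lem:comp}, $u_t$ vanishes at some $z\in\partial G$. Then $\beta_t=0$ and $z\in\partial\Ome\cap\partial B$. At $z$ the slope of $u_t$ is at least $\alpha$, and the slope of $v$ is less than $\alpha$. So, near $z$, $u_t-v$ decreases in the outward normal direction of $\Ome$. Starting from a point of $G$ close to $z$, we can then reach $\partial\Ome$ inside $\boN$. This is a contradiction.

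The disk $B'=\{v>\beta_t\}$ contains $\boN\cup\{y\}$ and has radius at most $R$. The sets $\overline D_i\cap B'$ lie in $\boN$, and each is empty or connected by Proposition~\ref{prop:reach}. So $\boN$ has at most two components.

By Lemma~\ref{lem:comp}, a Jordan curve in $B'\cap\{u_t\le v\}$ cannot enclose, within $B'$, a point where $u_t>v$. If two negative sectors of $u_t-v$ at $y$ belonged to the same component of $\boN$, there would be such a curve through $y$ enclosing a positive sector. Since there are at least two negative sectors, we obtain $(i)$ and $(ii)$.

A second point of tangency could be joined to $y$ through each of the two components. This would again enclose a positive sector, so $(iii)$ holds.

Finally, if $t>0$, then $\boN\cup\{y\}$ is a connected subset of $\{u<v\}$ that meets both closed holes. By $(i)$, applied with $t=0$, $v$ cannot be tangent to $u$.
\end{proof}

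By Proposition~\ref{prop:grad}, this result applies to $v_x$ for every $x\in\Ome$.

\section{Main Theorems and applications}\label{sec:main}

Given an equator of $\s^2$, we denote by $s\in[-\pi/2,\pi/2]$ the latitude and by $\theta$ the longitude.

\begin{theorema}\label{th:A}
Let $f$ satisfy \eqref{eq:hypo}. Let $\Ome\subset\s^2$ be a topological annulus with $C^2$ boundary, and let $u\in C^2(\overline\Ome)$ solve \eqref{eq:oep}. Then, for a suitable choice of the equator and of the origin of longitudes,
$$
\Ome=\{|s|<\gamma(\theta)\}\quad\text{with }0<\gamma<\pi/2,
$$
$u$ is even in $s$, and $u_s<0$ in $\Ome\cap\{s>0\}$. Every sublevel set of $u$ (extended by $0$) projects orthogonally onto a convex subset of the equatorial plane. Moreover, one of the following holds.
\begin{enumerate}
\item \emph{(Band)} $\gamma$ is constant and $u$ depends only on $s$.
\item \emph{(Delaunay type of order $N$)} There is an integer $N\ge2$ such that $\gamma$ and $u$ are even and $2\pi/N$-periodic in $\theta$. For $0<\theta<\pi/N$, $\gamma$ is strictly decreasing and $u_\theta<0$ in $\Ome$.
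\end{enumerate}
\end{theorema}

\begin{theorema}\label{th:B}
Let $f$ satisfy \eqref{eq:hypo}. Two solutions of Delaunay type with the same order $N$, the same constant $\alpha$ and the same maximum differ by an isometry of $\s^2$.
\end{theorema}

\subsection{Applications}

By Hadamard's formula, a smooth domain is critical for the first Dirichlet eigenvalue $\lambda_1$, under area preserving deformations, exactly when its first eigenfunction solves \eqref{eq:oep} with $f(x)=\lambda_1x$. The constant $\alpha$ is then the same on all boundary components.

\begin{corollary}[Extremal annuli for the first eigenvalue]
Every smooth annulus of $\s^2$ that is critical for $\lambda_1$ at fixed area is a band centered on a great circle, or is of Delaunay type.
\end{corollary}

Hypothesis \eqref{eq:hypo} also holds for $f(x)=\lambda x+c$ with $c\ge0$, and for the classical reaction terms below.

\begin{corollary}[Allen--Cahn and Fisher--KPP equations]
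Let $\lambda>0$, and let $f(x)=\lambda(x-x^3)$ or $f(x)=\lambda(x-x^2)$. Every $f$-extremal annulus of $\s^2$ is a band centered on a great circle, or is of Delaunay type.
\end{corollary}

The signs of $u_s$ and $u_\theta$ in Theorem~\ref{th:A} also locate the critical points.

\begin{corollary}
Under the hypotheses of Theorem~\ref{th:A}, the critical set of $u$ is either a great circle, or the set of vertices of a regular $2N$-gon inscribed in a great circle, with $N\ge2$. In the second case absolute maxima and saddles alternate. In particular, $u$ never has exactly one maximum point.
\end{corollary}

\subsection{Proof of Theorem A}

For $n\in\s^2$, let $\sigma_n(p)=p-2\lan p,n\ran n$.

\begin{defn}
A triple $(x,n,t)$, with $t\ge0$ and $x,\sigma_nx\in\Ome$, is a \emph{crossed contact} if $u$ and $u_t\circ\sigma_n$ are tangent at $x$ and
$$
\lan x,n\ran>0>\lan C(x),n\ran.
$$
\end{defn}

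\begin{claim}\label{cl:rigid}
If $(x,n,t)$ is a crossed contact, then $t=0$ and $\sigma_n$ is a symmetry.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:rigid}]
We begin with two observations. First, let $t>0$ and assume that $u$ and $u_t\circ\sigma_n$ are tangent at $x$, where $x$ and $y=\sigma_nx$ lie in $\overline\Ome$. Then $\tau_{u_t}(y)=\tau_u(x)\le\tau_0$, so $y\in\Ome$ by Proposition~\ref{prop:family}. Hence $u(x)=u_t(y)>0$, and $x\in\Ome$ too. In particular, $u$ and $u_t\circ\sigma_n$ cannot agree on a component of $\Ome\cap\sigma_n\Ome$, since they would be tangent on its boundary.

Second, let $(x,n,t)$ be a crossed contact that violates the claim. Then $u-u_t\circ\sigma_n\not\equiv0$ near $x$. Since $C(x)\neq x$, the gradient of $u_t$ at $y=\sigma_nx$ is not zero. Since $\lan x,n\ran\ne0$, the map $n\mapsto\sigma_nx$ is a local diffeomorphism. So we can vary $n$ along a path $n_h$ that moves $y$ in the direction $-\nabla u_t(y)$. Lemma~\ref{lem:pers} applies to the functions $u-u_{t'}\circ\sigma_{n_h}$. It gives crossed contacts for all $t'>t$ close to $t$.

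Suppose now that the claim is false, and let $t_*$ be the supremum of $t$ over all crossed contacts. The second observation gives $t_*>0$, and Proposition~\ref{prop:family}$(iv)$ gives $t_*<b$. By compactness and the first observation, there are $x$ and $n$, with $x,\sigma_nx\in\Ome$, such that $u$ and $u_{t_*}\circ\sigma_n$ are tangent at $x$ and
$$
\lan x,n\ran\ge0\ge\lan C(x),n\ran.
$$
If $\lan x,n\ran=0$, then $u(x)=u_{t_*}(x)$, which is false. If $\lan C(x),n\ran=0$, then $v_x\circ\sigma_n=v_x$. So $v_x$ is tangent to $u$ at $x$ and to $u_{t_*}$ at $\sigma_nx$, contrary to Proposition~\ref{prop:two}$(iv)$. Hence $(x,n,t_*)$ is a crossed contact. The second observation now contradicts the definition of $t_*$.
\end{proof}

\begin{claim}\label{cl:exist}
There is a crossed contact.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:exist}]
Let $u(x_0)=M$. By Proposition~\ref{prop:two}$(ii)$, the Hessian of $u-v_{x_0}$ at $x_0$ is traceless and not zero. So $\nabla^2u(x_0)$ has eigenvalues $-a_1,-a_2$ with
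$$
a_1>f(M)/2>a_2.
$$
Let $p(\xi)$ be the unit speed geodesic with $p(0)=x_0$ that is tangent to the first eigendirection. Let $(e,e^\perp)$ be the positive orthonormal frame at $p=p(\xi)$ for which $e$ makes an angle $\omega$ with $p'(\xi)$. For small $\delta>0$, the points $x^\pm=\exp_p(\pm\delta e)$ are exchanged by $\sigma_e$.

For small $\delta$ there are unique $t_+,t_-\ge0$ with
$$
\min(t_+,t_-)=0,\qquad u_{t_+}(x^+)=u_{t_-}(x^-).
$$
They are small and depend continuously on $(\xi,\omega)$. The Harnack inequality and the interior gradient estimate give $|\nabla(u_t-u)|\le K(u_t-u)$ near $x_0$, with $K$ independent of small $t$. Also $|u(x^+)-u(x^-)|=O(\delta|\xi|+\delta^2)$. Let $X^\pm$ be the parallel transport of $\nabla u_{t_\pm}(x^\pm)$ to $p$. As $(\xi,\delta)\to0$ we get, uniformly in $\omega$,
\begin{equation}\label{eq:X}
X^\pm=\nabla u(p)\pm\delta\,\nabla^2u(p)e+o(\delta).
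\end{equation}

The functions $u_{t_+}$ and $u_{t_-}\circ\sigma_e$ are tangent at $x^+$ when the following two quantities vanish:
\begin{align*}
F_1&=\lan X^++X^-,e\ran=-2a_1\xi\cos\omega+o(\xi)+O(\delta),\\
F_2&=\delta^{-1}\lan X^+-X^-,e^\perp\ran=(a_1-a_2)\sin2\omega+o(1).
\end{align*}
Choose $\omega_0$ small, then $\xi_0$ small, and then $\delta$ small. On the rectangle $|\xi|\le\xi_0$, $|\omega|\le\omega_0$, the function $F_1$ has opposite signs on the sides $\xi=\pm\xi_0$, and $F_2$ has opposite signs on the sides $\omega=\pm\omega_0$. By the Poincar\'e--Miranda theorem, they have a common zero.

At this zero we may assume that $t_+=0$, after changing $e$ into $-e$ if necessary. From $F_1=0$ and \eqref{eq:X} we get $\lan X^+,e\ran=\delta(-a_1+o(1))$, where $o(1)$ is now small with $\omega_0$, $\xi_0$ and $\delta$. We have $\lan x^+,e\ran=\sin\delta>0$, and \eqref{eq:center} gives
$$
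\lan C(x^+),e\ran=\delta\Big(1-\frac{2a_1}{f(M)}+o(1)\Big)<0.
$$
So $(x^+,e,t_-)$ is a crossed contact.
\end{proof}

We now fix a crossed contact $(\bar x,n,0)$, so that $\sigma_n$ is a symmetry. We take $n$ as the north pole. Let $\boE$ be the equator, $\s^2_+$ the open northern hemisphere, and $\Ome_+=\Ome\cap\s^2_+$.

\begin{claim}\label{cl:swap}
The reflection $\sigma_n$ exchanges the holes, so $\boE\subset\Ome$ and, say, $\overline D_1\subset\s^2_+$. The function $u$ has no critical point in $\Ome_+$. For each $x\in\partial D_1$, the normal geodesic $E(x,\cdot)$ reaches $\boE$ at a distance $r(x)<R$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:swap}]
Let $\boN=\{u<v_{\bar x}\}$. Consider the folding map, equal to $\sigma_n$ on $\s^2_+$ and to the identity elsewhere. It preserves $u$, and it brings each point of $\s^2_+$ strictly closer to $C(\bar x)$. So it sends the connected set $\boN\cup\{\bar x\}$ into $\boN$. If $\sigma_n$ preserved each hole, the image would meet both closed holes, contrary to Proposition~\ref{prop:two}$(i)$. So $\sigma_n$ exchanges the holes.

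If $x\in\Ome_+$ and $C(x)\in\boE$, then $v_x$ is tangent to $u$ at both $x$ and $\sigma_nx$. Proposition~\ref{prop:two}$(iii)$ forbids this. Since $\Ome_+$ is connected and contains $\bar x$, we get $\lan C,n\ran<0$ on $\Ome_+$. In particular $C(x)\ne x$ there, so $\nabla u(x)\ne0$.

For $x\in\partial D_1$ we have $C(x)=E(x,R)$. So $r(x)\le R$, by continuity. Suppose that equality holds. By Proposition~\ref{prop:reach} and the symmetry, $C(x)$ is at distance $R$ from both holes. So the disk $B$ of $v_x$ lies in $\Ome$. Both $u$ and $v_x$ have boundary slope $\alpha$, hence $\limsup v_x/u\le1$ at $\partial B$. If $c=\sup_Bv_x/u$ were greater than $1$, the strong maximum principle would give $v_x=cu$ in $B$, which is absurd. So $v_x\le u$. Hopf's lemma at $x$ now gives $v_x=u$ in $B$, a contradiction.
\end{proof}

It follows that $\boE$ is the set of points equidistant from the two holes. Therefore \emph{every symmetry preserves $\boE$}.

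Let $\Pi$ be the orthogonal projection of $\overline{\s^2_+}$ onto the closed equatorial disk. The preimages of chords are the half circles centered on $\boE$. We say that a subset of $\overline{\s^2_+}$ is \emph{$\Pi$-convex} if its projection is convex.

\begin{claim}\label{cl:convex}
For every $\ell\ge0$, the set $\{u\le\ell\}\cap\overline{\s^2_+}$ is $\Pi$-convex.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:convex}]
The curvature of the plane curve $\Pi(\partial D_1)$ vanishes at $\Pi x$ exactly when the osculating circle of $\partial D_1$ at $x$ is centered on $\boE$, that is, when $\kappa(x)=\cot r(x)$. This never happens, since $\kappa\le\cot R<\cot r(x)$. By continuity, the nearby level curves also project to simple closed curves of nonvanishing curvature. So the claim holds for $\ell\le\eps$, for some $\eps>0$.

On $\overline{\s^2_+}$, define the lower semicontinuous function
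$$
u_*(z)=\min\big\{\max(u(x),u(y))\ \big|\ \Pi z\in[\Pi x,\Pi y]\big\}\le u(z).
$$
We have to prove that $u_*=u$. This holds on $\boE$ and on $\{u\le\eps\}$. Moreover $u_*\ge\eps$ on $\{u\ge\eps\}$.

\medskip
\emph{Step 1: if a $C^2$ function $\varphi$ touches $u_*$ from below at $z\in\Ome_+$, and $\nabla\varphi(z)\ne0$, then $\Delta\varphi+f(\varphi)\le0$ at $z$.}

This is clear if $u_*(z)=u(z)$. So let $\ell_0=u_*(z)<u(z)$, and note that $f(\ell_0)>0$. Let $(x,y)$ be an optimal pair for $z$. Then $z$ lies strictly between $x$ and $y$. If $u(x)<\ell_0$, we could move $x$ and obtain $\varphi\le u_*\le\ell_0$ in a neighborhood of $z$, contrary to $\nabla\varphi(z)\ne0$. So every optimal pair satisfies $u(x)=u(y)=\ell_0$.

It follows that $x$ and $y$ are local minima of $u$ along the circle through $x,z,y$. If one of them lies on $\boE$, we use here that $u$ is even. Let $(r,\vartheta)$ be polar coordinates about a center of this circle, with $\overline{\s^2_+}=\{0\le\vartheta\le\pi\}$, and let $r_0$ be the radius. Then
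$$
u_\vartheta=0,\ \ u_{\vartheta\vartheta}\ge0\ \text{ at $x$ and $y$},\qquad
\varphi_\vartheta=0,\ \ \varphi_{\vartheta\vartheta}\le0\ \text{ at }z.
$$
Of the two antipodal centers, we choose the one for which $\varphi_r(z)>0$.

Move $x$ radially by $h>0$ and keep $y$ fixed. The arc between them moves radially at $z$ by $c_0h+O(h^2)$, with $c_0>0$. The inequality $\varphi\le u_*$ then gives $u_r(x)\ge c_0\varphi_r(z)>0$. In the same way $u_r(y)>0$.

So, for $\ell$ near $\ell_0$, we can move $x$ and $y$ radially to the level $u=\ell$. The circle centered on $\boE$ through the two new points has an equation
$$
\cos r=A_0(\ell)+A_1(\ell)\,\xi\sin r,\qquad\xi=\cos\vartheta,
$$
with $A_0,A_1$ of class $C^2$ and $A_1(\ell_0)=0$. Solve it as $r=r(\xi,\ell)$, and denote by dots the derivatives in $\ell$ at $\ell_0$. We find
\begin{align*}
\dot r&=-\frac{\dot A_0}{\sin r_0}-\dot A_1\xi,\\
L:=\ddot r-\dot r^2\cot r_0&=-2(\cot r_0)\,\dot r\,(\dot r+\dot A_1\xi)-\frac{\ddot A_0}{\sin r_0}-\ddot A_1\xi.
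\end{align*}
Since $\dot r+\dot A_1\xi$ is constant, both $\dot r$ and $L$ are affine functions of $\xi$.

At $x$ and $y$, differentiating $u(r(\xi,\ell),\vartheta)=\ell$ gives $u_r=1/\dot r$ and $u_{rr}=-\ddot r/\dot r^3$. So $\dot r>0$ at these points, and the equation of $u$ gives
$$
L\ge f(\ell_0)\,\dot r^3 .
$$
The right-hand side is convex in $\xi$ between $x$ and $y$. Hence the same inequality holds at $z$.

At $z$ we have $\varphi(r(\xi,\ell),\vartheta)\le\ell$, with equality for $\ell=\ell_0$. So $\varphi_r=1/\dot r$ and $\varphi_{rr}\le-\ddot r/\dot r^3$. Therefore $\Delta\varphi+f(\varphi)\le-L/\dot r^3+f(\ell_0)\le0$.

\medskip
\emph{Step 2: conclusion.} Suppose that $c=\max_{\{u\ge\eps\}}u/u_*>1$. The maximum is attained on a compact set $Z\subset\Ome_+$. Choose $z\in Z$ where $u$ is largest, and put
$$
h=\exp\big(K(u-u(z)-\dist(\cdot,z)^2)\big)-1.
$$
Let $\Lambda$ be a Lipschitz constant of $f$ on $[0,M]$. By Claim~\ref{cl:swap}, $\nabla u(z)\ne0$. So, for large $K$, we have $\Delta h>\Lambda|h|$ on a small closed disk around $z$. Also $h<0$ on $Z\setminus\{z\}$.

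For small $\delta>0$, the function $u_*-u/c-\delta h$ is positive on the boundary of this disk and vanishes at $z$. So it has an interior minimum $-\eta\le0$, at a point $z'$. Since $u_*\ge u/c$, we have $\eta\le\delta h(z')$. The function $\varphi=u/c+\delta h-\eta$ touches $u_*$ from below at $z'$, with nonzero gradient. As $u/c$ is a subsolution,
$$
\Delta\varphi+f(\varphi)\ge\delta(\Delta h-\Lambda|h|)>0\quad\text{at }z'.
$$
This contradicts Step 1.
\end{proof}

A \emph{vertical} circle is a great circle through $\pm n$. A \emph{vertical} reflection is the reflection in such a circle.

\begin{claim}\label{cl:equator}
If $\sigma$ is a vertical reflection, every component of $\{u\circ\sigma\ne u\}$ meets $\boE$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:equator}]
Let $\pm a$ be the points where the mirror meets $\boE$. Take polar coordinates $(r,\vartheta)$ about $a$ with $\s^2_+=\{0<\vartheta<\pi\}$. Let $\sigma_\mu(r,\vartheta)=(r,2\mu-\vartheta)$, so that $\sigma=\sigma_{\pi/2}$. Suppose that the claim fails. Applying $\sigma$ and $\sigma_n$, and orienting $\vartheta$ suitably, we find a component $G$ of $\{u\circ\sigma>u\}$ contained in $\{\pi/2<\vartheta<\pi\}$. For $\pi/2\le\mu<\pi$, put
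$$
G_\mu=G\cap\{\vartheta>\mu\}\cap\{u\circ\sigma_\mu>u\}.
$$

If $p\in\partial G$ and $\vartheta(p)\ge\mu$, then $\sigma_\mu p$ lies between $\sigma p$ and $p$ on a half circle centered at $a$. Since $u(\sigma p)=u(p)$, Claim~\ref{cl:convex} gives $u(\sigma_\mu p)\le u(p)$. Hence every point of $\overline G\cap\{\vartheta\ge\mu\}$ where $u\circ\sigma_\mu>u$ belongs to $G_\mu$. In particular, $G_\mu$ is a union of components of $\{u\circ\sigma_\mu>u\}$.

We have $G_{\pi/2}=G$, and being nonempty is an open condition on $\mu$. For $\mu$ close to $\pi$ we have $\overline G_\mu\subset\Ome$, so $G_\mu$ is empty by Lemma~\ref{lem:comp}. Thus $\mu_*=\sup\{\mu\,|\,G_\mu\ne\emptyset\}$ lies in $(\pi/2,\pi)$, and $G_{\mu_*}=\emptyset$. By Lemma~\ref{lem:cont}, $\sigma_{\mu_*}$ is a symmetry. But it does not preserve $\boE$.
\end{proof}

If $u$ is invariant under all rotations about $n$, we are in case 1 of the theorem, and $u_s<0$ in $\Ome_+$ by Claim~\ref{cl:swap}. From now on we assume that this is not so. The symmetries form a closed group that preserves $\boE$, so there are only finitely many of them.

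\begin{claim}\label{cl:polar}
If a reflection $\sigma$ is not a symmetry, then $u\circ\sigma-u$ changes sign on each side of its mirror. Moreover $n\in\overline D_1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:polar}]
The vectors $e$ for which $\sigma_e$ is not a symmetry form the complement of a finite subset of $\s^2$. This set is connected. Consider the subset of those $e$ for which $u\ge u\circ\sigma_e$ on $\{\lan\cdot,e\ran>0\}$. It is relatively closed, and it is open by Lemma~\ref{lem:cont}. It cannot contain both $e$ and $-e$, so it is empty. This proves the first statement.

If a vertical circle missed $\overline D_1$, both holes would lie on the same side of it. The same would hold for nearby vertical circles, so we may assume that its reflection $\sigma$ is not a symmetry. Lemma~\ref{lem:comp} would give $u\ge u\circ\sigma$ on the other side, contrary to the first statement. So the convex set $\Pi\overline D_1$ meets every line through the origin. Hence it contains the origin.
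\end{proof}

By Claims~\ref{cl:convex} and~\ref{cl:polar}, $u$ is nonincreasing in $|s|$ along each meridian.

\begin{claim}\label{cl:mirror}
If $u_\theta(p)=0$ at a point $p\in\Ome$, the vertical reflection $\sigma$ that fixes $p$ is a symmetry.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:mirror}]
Suppose not. We may assume that $p\in\overline{\s^2_+}$. The meridian segment $I=[p,\sigma_np]$ lies in $\Ome$. The function $w=u\circ\sigma-u$ vanishes on the mirror and has a critical zero at $p$, of finite order $j\ge2$. Let $H$ be an open hemisphere bounded by the mirror. It contains $j$ sectors at $p$.

If $p\notin\boE$, let $S_1$ be the sector in $H$ adjacent to $I$, and let $S_2$ be the next one. If $p\in\boE$, then $w$ is even across $\boE$ and odd across the mirror. So $j$ is odd, $j\ge3$, and $\boE$ runs through the middle sector in $H$. In this case let $S_1$ be the middle sector, and let $S_2$ be the next one to the north. Write $\{w_1,w_2\}=\{u,u\circ\sigma\}$, with $w_2>w_1$ in $S_2$. Then $w_1>w_2$ in $S_1$.

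By Claim~\ref{cl:equator}, there is a simple arc that leaves $p$ through $S_2$, stays in $H\cap\s^2_+\cap\{w_2>w_1\}$, and ends at a point of $\boE$ where $w_2>w_1$. This arc, its image under $\sigma_n$ and the segment $I$ form a Jordan curve. The curve bounds a disk $G\subset H$, which contains $S_1$ near $p$.

On $\partial G$ we have $w_2>0$ and $w_2\ge w_1$. Each closed hole of $w_2$ is connected and misses $\partial G$. It also contains one of the poles $\pm n$, which lie outside $\overline G$. So $w_2>0$ on $\overline G$. Lemma~\ref{lem:comp} now gives $w_1\le w_2$ in $G$, which is false in $S_1$.
\end{proof}

We can now finish the proof. Let $N$ be the number of vertical reflections that are symmetries. Claim~\ref{cl:mirror}, applied at a maximum point, gives $N\ge1$. The $N$ mirrors are equally spaced and cut $\s^2$ into $2N$ lunes. The intersection of $\Ome$ with an open lune is connected, so $u_\theta$ has a strict sign there, by Claim~\ref{cl:mirror}. We choose the origin of longitudes so that $u_\theta<0$ for $0<\theta<\pi/N$.

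If $N=1$, then $u$ is even in $\theta$ and nonincreasing for $\theta\in[0,\pi]$. The reflection $\theta\mapsto\pi-\theta$ then contradicts Claim~\ref{cl:polar}. So $N\ge2$.

The open convex set $\Pi D_1$ is invariant under the rotation of angle $2\pi/N$, so it contains the origin. Thus the projected sublevel sets are convex neighborhoods of the origin. Since $\nabla u\ne0$ on $\Ome_+\cup\partial D_1$, it follows that $u_s<0$ there. Hence $\Ome=\{|s|<\gamma(\theta)\}$ with $0<\gamma<\pi/2$.

The sign of $u_\theta$ shows that $\gamma$ is nonincreasing on $[0,\pi/N]$. If it were constant on an interval, unique continuation would make all small rotations about $n$ symmetries. So $\gamma$ is strictly decreasing, and Theorem~\ref{th:A} is proved.\qed

\subsection{Proof of Theorem B}

Let $u\ne\tilde u$ be two such solutions, both in the position given by Theorem~\ref{th:A}. They attain their common maximum at the point $a$ where $s=\theta=0$. So $\tilde u-u$ has a critical zero at $a$. It is even in $s$, so the half equator $\theta>0$ starts inside a sector $S_1$. Let $S_2$ be the next sector to the north. We may assume that $\tilde u>u$ in $S_2$. Let $G$ be the component of $\{\tilde u>u\}$ that contains $S_2$. We claim that
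$$
G\subset T=\{s>0,\ |\theta|<\pi/N\}.
$$

Otherwise, using the symmetry $\theta\mapsto-\theta$, we find a simple arc that leaves $a$ through $S_2$, stays in $T\cap\{\theta>0\}$, and ends on $\boE$ or on $\{\theta=\pi/N\}$. Along it, $\tilde u>u$ except at $a$. If it ends on $\{\theta=\pi/N\}$, we extend it by reflection in this meridian. We then add its mirror image across $\boE$. This gives a Jordan curve on which $\tilde u>0$ and $\tilde u\ge u$. It bounds a disk that contains $S_1$ near $a$ and avoids the poles. So this disk avoids the holes of $\tilde u$, and Lemma~\ref{lem:comp} gives a contradiction.

Let $\Phi_h$ be the rotation flow that carries $n$ to $a$ in time $\pi/2$. Its orbits project to lines parallel to $a$. The projected sublevel sets of $u$ and $\tilde u$ are convex, and symmetric about the lines $\theta=\pm\pi/N$. So, at points of $\Pi T$, their outer normals make an angle at most $\pi/N\le\pi/2$ with $a$. Hence $u$ and $\tilde u$ are nondecreasing along the flow in $\overline T$.

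For $h\ge0$, let $G_h$ be the set of points $p$ such that $\tilde u(\Phi_{-h}p)>u(p)$ and the orbit from $\Phi_{-h}p$ to $p$ lies in $\overline G$. By monotonicity, $\tilde u>u$ along such an orbit, so the orbit actually lies in $G$. Therefore $G_h$ is a union of components of $\{\tilde u\circ\Phi_{-h}>u\}$, and being nonempty is an open condition on $h$.

Since $G_0=G\subset T$, the number $h_*=\sup\{h\,|\,G_h\ne\emptyset\}$ lies in $(0,\pi/2]$, and $G_{h_*}=\emptyset$. Lemma~\ref{lem:cont} gives $\tilde u\circ\Phi_{-h_*}\equiv u$. For both solutions, $\boE$ is the set of points equidistant from the holes. So $\Phi_{h_*}$ preserves $\boE$, which is false.\qed

\begin{remark}
Concavity of $f$, as opposed to the monotonicity of $f(x)/x$ assumed in \cite{EM}, is needed only in Proposition~\ref{prop:family}. We do not know whether Theorem~\ref{th:A} holds under that weaker assumption.
\end{remark}

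\begin{thebibliography}{99}
\small

\bibitem{AL} B. Andrews and H. Li, Embedded constant mean curvature tori in the three-sphere, \emph{J. Differential Geom.}, {\bf 99} (2015), 169--189.

\bibitem{BCN} H. Berestycki, L. A. Caffarelli and L. Nirenberg, Monotonicity for elliptic equations in unbounded Lipschitz domains, \emph{Comm. Pure Appl. Math.}, {\bf 50} (1997), 1089--1111.

\bibitem{Br} S. Brendle, Embedded minimal tori in $S^3$ and the Lawson conjecture, \emph{Acta Math.}, {\bf 211} (2013), 177--190.

\bibitem{BO} H. Brezis and L. Oswald, Remarks on sublinear elliptic equations, \emph{Nonlinear Anal.}, {\bf 10} (1986), 55--64.

\bibitem{CFM} A. Cerezo, I. Fern\'andez and P. Mira, On the classification of Serrin planar domains, arXiv:2601.09649.

\bibitem{CS} A. Colesanti and P. Salani, Quasi-concave envelope of a function and convexity of level sets of solutions to elliptic equations, \emph{Math. Nachr.}, {\bf 258} (2003), 3--15.

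\bibitem{CuS} P. Cuoghi and P. Salani, Convexity of level sets for solutions to nonlinear elliptic problems in convex rings, \emph{Electron. J. Differential Equations}, {\bf 2006}, no. 124, 1--12.

\bibitem{EMa1} J. M. Espinar and D. A. Mar\'in, An overdetermined eigenvalue problem and the Critical Catenoid conjecture, \emph{Preprint}.

\bibitem{EMa2} J. M. Espinar and D. A. Mar\'in, Extremal domains in $\s^2$: geometric and analytic methods, arXiv:2410.23777.

\bibitem{EM} J. M. Espinar and L. Mazet, Characterization of $f$-extremal disks, \emph{J. Differential Equations}, {\bf 266} (2019), 2052--2077.

\bibitem{FMW} M. M. Fall, I. A. Minlend and T. Weth, Serrin's overdetermined problem on the sphere, \emph{Calc. Var. Partial Differential Equations}, {\bf 57} (2018); arXiv:1612.03717.

\bibitem{GM} J. A. G\'alvez and P. Mira, Uniqueness of immersed spheres in three-manifolds, \emph{J. Differential Geom.}, {\bf 116} (2020), 459--480.

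\bibitem{HW} P. Hartman and A. Wintner, On the local behavior of solutions of non-parabolic partial differential equations, \emph{Amer. J. Math.}, {\bf 75} (1953), 449--476.

\bibitem{Kl} W. Klingenberg, Contributions to Riemannian geometry in the large, \emph{Ann. of Math.}, {\bf 69} (1959), 654--666.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, The structure of complete embedded surfaces with constant mean curvature, \emph{J. Differential Geom.}, {\bf 30} (1989), 465--503.

\bibitem{KP} S. Kumaresan and J. Prajapat, Serrin's result for hyperbolic space and sphere, \emph{Duke Math. J.}, {\bf 91} (1998), 17--28.

\bibitem{PZ} D. Parise and J. J. Zhu, Uniqueness of free boundary minimal annuli, arXiv:2609.17512.

\bibitem{Ro} A. Ros, A two-piece property for compact minimal surfaces in a three-sphere, \emph{Indiana Univ. Math. J.}, {\bf 44} (1995), 841--849.

\bibitem{RSW} D. Ruiz, P. Sicbaldi and J. Wu, Overdetermined elliptic problems in nontrivial contractible domains of the sphere, arXiv:2210.10826.

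\bibitem{Se} J. Serrin, A symmetry problem in potential theory, \emph{Arch. Rational Mech. Anal.}, {\bf 43} (1971), 304--318.

\bibitem{So} R. Souam, Remarks on the critical catenoid and an overdetermined eigenvalue problem in $\s^2$, arXiv:2610.06386.

\bibitem{We} H. F. Weinberger, Remark on the preceding paper of Serrin, \emph{Arch. Rational Mech. Anal.}, {\bf 43} (1971), 319--320.

\end{thebibliography}
\end{document}
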